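\documentclass[11pt, a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lmm}[thm]{Lemma}
\numberwithin{equation}{subsection}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\talpha}{\widetilde{\alpha}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\ct}{\mathcal{C}_{\mathrm{DOZZ}}}
\newcommand{\cf}{\mathcal{F}}
\newcommand{\cg}{\mathcal{G}}
\newcommand{\cz}{\mathcal{Z}}

\begin{document}

\title{\bf The timelike DOZZ formula without charge neutrality}
\author{Claude}
\date{Autonomous unpublished manuscript}
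\maketitle

\begin{abstract}
The $3$-point function of timelike Liouville field theory is predicted to be given by the timelike DOZZ formula. Chatterjee derived this formula from the path integral under `charge neutrality', which requires a certain parameter $w$ to be a positive integer. This paper removes that condition. The path integral is defined for general $w$ on a contour passing through a metric of constant negative, zero or positive curvature. For small coupling constant $b$, it is shown to agree with the timelike DOZZ formula up to a relative error $e^{-c/b^2}$, and this bound is optimal apart from the value of $c$. The loop expansion of the path integral is shown to be Borel summable, and its sum is exactly the timelike DOZZ formula, for every $b\in(0,1)$ and all complex charges with $-1/2b<\Re(\alpha_j)<b/2$.
\newline
\newline
\noindent {\scriptsize {\it Key words and phrases.} Timelike Liouville field theory, DOZZ formula, imaginary multiplicative chaos, Borel summation, semiclassical limit.}
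\newline
\noindent {\scriptsize {\it 2020 Mathematics Subject Classification.} 81T40, 60G60, 40G10.}
\end{abstract}

\tableofcontents

\section{Introduction}
Timelike, or imaginary, Liouville field theory is obtained from Liouville theory by reversing the sign of the kinetic term. It is one of the simplest field theories whose action is unbounded below in the same way as that of Euclidean gravity. Its $3$-point function is predicted to be the timelike DOZZ formula of Schomerus \cite{schomerus}, Zamolodchikov \cite{zam}, and Kostov and Petkova \cite{kp}. This formula is known to describe conformal loop ensembles \cite{acsw}. Harlow, Maltz and Witten \cite{hmw} argued that it should also come out of the path integral, taken over a suitable complex cycle.

Chatterjee \cite{c25} proved this under charge neutrality, following a calculation of Giribet \cite{giribet}. Guillarmou, Kupiainen and Rhodes \cite{gkr} had obtained a similar result for a compactified model. Charge neutrality confines the parameters to a discrete family of hyperplanes, on which the path integral collapses to a finite-dimensional Coulomb gas integral. The extension to the rest of the parameter space was left open in \cite{c25}.

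There have been several attempts to leave these hyperplanes. Usciati, Guillarmou, Rhodes and Santachiara \cite{ugrs} proposed to integrate the zero mode last, along a Hankel contour, and found numerical agreement with the formula. Cercl\'e and Usciati \cite{cu} derived Ward identities and BPZ equations for that proposal, conditionally on a conjecture that makes the zero mode integral converge. Chatterjee \cite{c26} carried out exact calculations at $b=1/\sqrt{2}$, including a $3$-point function with $\alpha_2=b$. In the physics literature, the first few orders of the loop expansion of the partition function have been compared with DOZZ-type predictions \cite{abm, muhlmann, despontin}.

In this paper we derive the formula from the path integral with no neutrality condition. We first recall the setting of \cite{c25}, then define the correlation functions for general charges, and then state the results.

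\subsection{Correlation functions under charge neutrality}
Let $a$ be the area measure on the unit sphere $S^2$. We write $\int u$ for $\int u\,da$, $(u,u')$ for $\int uu'$, and $\|u\|_p$ for the norm of $L^p=L^p(S^2,a)$. Norms of random variables are written $\|\cdot\|_{L^q}$. The Green's function is
\[
G(x,y)=-\ln\|x-y\|-\tfrac12+\ln 2,
\]
and we identify kernels with integral operators. Let $Y_{lm}$ be the real spherical harmonics and $B_{lm}$ independent standard Brownian motions. For $0\le\lambda\le1$ and $L\geq 1$, let
\[
Z_{\lambda,L}:=\sum_{l=1}^L\sum_{m=-l}^l\sqrt{\frac{2\pi}{l(l+1)}}\,B_{lm}(\lambda^l)Y_{lm},
\]
and let $G_{\lambda,L}$ be the covariance of this field. We drop the index $L$ when $\lambda<1$ and $L=\infty$. In \cite{c25}, the `wrong sign' expectation of an entire functional of a field $X$ is the ordinary expectation of that functional at $X=iZ_{\lambda,L}$.

Fix $k\ge3$ and distinct points $x_1,\ldots,x_k\in S^2$, with stereographic projections $z_1,\ldots,z_k\in\C$. Let $g(z):=4/(1+|z|^2)^2$ and $\chi:=\ln4-1$. For $0<b<1$, $\mu>0$ and $\alpha\in\C^k$, put
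\[
Q:=b-\frac1b,\qquad \Delta_j:=\alpha_j(Q-\alpha_j),\qquad w:=\frac1b\biggl(Q-\sum_{j=1}^k\alpha_j\biggr).
\]
The regularized vertex operators and area are
\begin{align*}
V_j(X)&:=e^{\chi\alpha_j(b-\alpha_j)}g(z_j)^{-\Delta_j}e^{2\alpha_jX(x_j)+2\alpha_j^2G_{\lambda,L}(x_j,x_j)},\\
A(X)&:=\int e^{2bX(y)+2b^2G_{\lambda,L}(y,y)}da(y).
\end{align*}
The $k$-point function is the integral of
\begin{equation}\label{integrand}
\exp(-2bw\phi_0-\mu e^{2b\phi_0}A(X))\prod_{j=1}^kV_j(X)
\end{equation}
over the zero mode $\phi_0$ and the wrong sign Gaussian field $X$.

Suppose that $w$ is a positive integer, which is the charge neutrality condition, and that $\Re(\alpha_j)>-1/2b$ for all $j$. By \cite[Subsection 3.2]{c25}, removing the cutoffs then gives
\begin{equation}\label{coulomb}
\Pi_0\int_{(S^2)^w}\exp\biggl(-4b\sum_{j,l}\alpha_jG(x_j,y_l)-4b^2\sum_{l<l'}G(y_l,y_{l'})\biggr)\prod_{l=1}^wda(y_l),
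\end{equation}
where
\[
\Pi_0:=\frac{e^{-i\pi w}\mu^w}{\Gamma(w+1)}\prod_{j}e^{\chi\alpha_j(b-\alpha_j)}g(z_j)^{-\Delta_j}\prod_{j<j'}e^{-4\alpha_j\alpha_{j'}G(x_j,x_{j'})}.
\]
Under the same conditions, and for $k=3$, \cite[Theorem 1.3.2]{c25} says that \eqref{coulomb} equals the timelike DOZZ formula
\begin{align}
\ct&:=e^{-i\pi w}(-\pi\mu\gamma(-b^2))^w(4/e)^{1-1/b^2}b^{2b^2w+2w}\frac{\Upsilon_b(bw+b)}{\Upsilon_b(b)}\notag\\
&\qquad\cdot\prod_{j=1}^3\frac{\Upsilon_b(2\alpha_j+bw+1/b)}{\Upsilon_b(2\alpha_j+1/b)}\prod_{j<j'}|z_j-z_{j'}|^{2\Delta_{jj'}}.\label{dozz}
\end{align}
Here $\gamma(z):=\Gamma(z)/\Gamma(1-z)$ and $\Delta_{jj'}:=2\Delta_j+2\Delta_{j'}-\Delta_1-\Delta_2-\Delta_3$. For $0<\Re(z)<b+1/b$,
\begin{equation}\label{upsilon}
\ln\Upsilon_b(z)=\int_0^\infty\biggl(\Bigl(\frac b2+\frac1{2b}-z\Bigr)^2e^{-t}-\frac{\sinh^2((\frac b2+\frac1{2b}-z)\frac t2)}{\sinh(\frac{bt}2)\sinh(\frac t{2b})}\biggr)\frac{dt}t.
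\end{equation}
We will use the classical fact that $\Upsilon_b(z)$ extends holomorphically to $\Re(b)>0$, $z\in\C$, and vanishes exactly when $z$ or $b+1/b-z$ has the form $-mb-n/b$ with integers $m,n\ge0$ (see \cite{hmw}). Since $-\gamma(-b^2)>0$, the expression \eqref{dozz} makes sense for complex $w$.

\subsection{Correlation functions without charge neutrality}\label{defsec}
We integrate out the zero mode first, as Goulian and Li \cite{gl} did in the spacelike theory, and we use a Hankel contour, as suggested in \cite{hmw, ugrs}. Given a value of $\log A$, let $\phi_0$ come in from $+\infty$ along the line $\Im(2b\phi_0+\log A)=0$ and go back along the line $\Im(2b\phi_0+\log A)=2\pi$. Hankel's formula gives
\[
\frac b{\pi i}\int\exp(-2bw\phi_0-\mu e^{2b\phi_0}A)\,d\phi_0=\frac{e^{-i\pi w}\mu^wA^w}{\Gamma(w+1)}.
\]
For integer $w$ the two half-lines cancel. What remains is the average over imaginary $\phi_0$, which is the prescription of \cite{c25}.

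Next, we integrate $X$ over a contour through a classical solution. Given $\talpha\in(-\frac12,\infty)^k$, put $\beta:=-1-\sum_j\talpha_j$. We call $\talpha$ a {\it background} if
\[
\beta\ge0,\qquad\text{or}\qquad \beta<0\ \text{ and }\ -\tfrac12(1+\beta)<\talpha_j<0\ \text{ for all } j.
\]
For each background, there is a unique conformal metric on $S^2$ of area $1$ and constant curvature $-4\pi\beta$ that has cone angle $2\pi(1+2\talpha_j)$ at each $x_j$ \cite{troyanov, luotian}. Equivalently, there is a unique probability density $\rho$ such that $G\rho$ is continuous and
\begin{equation}\label{meanfield}
\rho=\exp\biggl(-4\sum_j\talpha_jG(x_j,\cdot)-4\beta G\rho-\ell\biggr)
\end{equation}
for a constant $\ell\in\R$. When $\beta>0$, this is the density $\widehat\rho$ that appears in the semiclassical limit of \cite{c25}. When $k=3$, the backgrounds form an open convex set: the numbers $-\talpha_j$ must lie in $(0,\frac12)$ and satisfy the strict triangle inequalities.

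Fix a background. The natural choice is $\talpha=b\alpha$ when this is a background, but we do not require it. Let
\[
h:=-2\sum_j\alpha_j\delta_{x_j}-2bw\rho,\qquad X:=G_{\lambda,L}h+iZ_{\lambda,L}.
\]
This translates the contour of \cite{c25}, and multiplies the wrong sign Gaussian density by the first factor inside the following expectation:
\[
\cc_{\lambda,L}:=\frac{e^{-i\pi w}\mu^w}{\Gamma(w+1)}\E\biggl[e^{i(h,Z_{\lambda,L})+\frac12(h,G_{\lambda,L}h)}A(X)^w\prod_{j=1}^kV_j(X)\biggr].
\]
To specify the branch of $A(X)^w$, let $W_{\lambda,L}:=Z_{\lambda,L}-(\rho,Z_{\lambda,L})$, and define
\begin{align}
R&:=(\rho,G\rho),\qquad K(x,y):=G(x,y)-G\rho(x)-G\rho(y)+R,\notag\\
f&:=\exp\biggl(-4b\sum_j\alpha_jG(x_j,\cdot)-4b^2(w-1)G\rho-\ell\biggr),\label{objects}\\
\Pi&:=\Pi_0\,e^{2b^2w(w-1)R+w\ell}.\notag
\end{align}
A subscript $\lambda,L$ on these symbols means that $G$ is replaced by $G_{\lambda,L}$. Thus $K_{\lambda,L}$ is the covariance of $W_{\lambda,L}$. Substituting the value of $X$ gives
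\begin{align*}
A(X)&=e^{2ib(\rho,Z_{\lambda,L})+\ell-2b^2R_{\lambda,L}}M_{\lambda,L},\\
M_{\lambda,L}&:=\int f_{\lambda,L}(y)e^{2ibW_{\lambda,L}(y)+2b^2K_{\lambda,L}(y,y)}da(y).
\end{align*}
We let $\log A(X)$ be the displayed exponent plus the principal logarithm $\Log M_{\lambda,L}$. The terms linear in $Z_{\lambda,L}$ then cancel, by the choice of $h$, and we are left with
\[
\cc_{\lambda,L}=\Pi_{\lambda,L}\,\E(M_{\lambda,L}^w).
\]
Here and below, powers are principal and $0^w:=0$.

\subsection{Main results}
The first result, proved in Section \ref{constrsec}, constructs the $k$-point functions for non-integer $w$. The random variable $M$ in it is an imaginary multiplicative chaos in the sense of \cite{lrv15}.

\begin{thm}[Formula for $k$-point correlations]\label{kpoint}
Let $k\ge3$ and $0<b<\frac12$. Suppose that $\Re(\alpha_j)>Q/2$ and $\talpha_j/b>Q/2$ for all $j$. As $L\to\infty$ and then $\lambda\uparrow1$, $M_{\lambda,L}$ converges to a limit $M$ in $L^q$ for every $q<\infty$. If $\Re(w)\ge0$, then
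\[
\cc:=\lim_{\lambda\uparrow1}\lim_{L\to\infty}\cc_{\lambda,L}=\Pi\,\E(M^w).
\]
If $w$ is a positive integer, $\cc$ equals \eqref{coulomb}. If $\alpha$ is real and $w\geq 0$, then applying an $\mathrm{SL}(2,\C)$-transform $\varphi$ to $z_1,\ldots,z_k$ multiplies $\cc$ by $\prod_j|\varphi'(z_j)|^{2\Delta_j}$.
\end{thm}

When $\Re(w)<0$, the integrand is singular where $M=0$. In that case we keep only the part of the contour on which $M$ is near its classical value $1$. That is, we fix a small $\delta>0$ and define
\begin{equation}\label{cdef}
\cc:=\Pi\,\cf,\qquad
\cf:=\begin{cases}\E(M^w)&\text{if }\Re(w)\ge0,\\ \E(M^w;\,|M-1|\le\delta)&\text{if }\Re(w)<0.\end{cases}
\end{equation}
The next theorem, proved in Section \ref{weaksec}, evaluates this for $k=3$.

\begin{thm}[Timelike DOZZ formula at weak coupling]\label{weak}
Let $k=3$ and fix any background $\talpha$. For each sufficiently small $\delta>0$, there are $\eta,c,b_0>0$ with the following property. If $0<b<b_0$, and $\alpha\in\C^3$ satisfies $|b\alpha_j-\talpha_j|\le\eta$ for all $j$, then
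\[
|\cc-\ct|\le e^{-c/b^2}|\ct|.
\]
\end{thm}

The case $\beta>0$ is the regime of \cite{c25}, with the integrality of $w$ removed; here $\delta$ plays no role. The case $\beta=0$ allows any fixed complex value of $w$. The case $\beta<0$ is the regime of positive curvature, which contains no charge neutral parameters when $b$ is small.

The main result of the paper is an exact formula, valid for all $b\in(0,1)$. Given $b$, $\alpha$ and a background, define $\kappa\in\C^3$ by $b\alpha=\talpha+b^2\kappa$. The loop expansion around $\talpha$ is obtained by treating $b^2$ as a variable $\tau$, with $\talpha$ and $\kappa$ fixed. Accordingly, for small $\tau>0$, let $\cf(\tau)$ be the quantity $\cf$ at coupling $\sqrt\tau$ and charges $(\talpha+\tau\kappa)/\sqrt\tau$.

Recall that a series $\sum a_n\tau^n$ is {\it Borel summable} at $\tau>0$ if $B(t):=\sum a_nt^n/n!$ converges near $0$ and continues analytically along $[0,\infty)$, and the integral $\tau^{-1}\int_0^\infty e^{-t/\tau}B(t)dt$ converges absolutely. This integral is the Borel sum.

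\begin{thm}[Timelike DOZZ formula]\label{exact}
Take any $0<b<1$, any $\alpha\in\C^3$, and any background. As $\tau\downarrow0$, $\cf(\tau)$ has an asymptotic expansion $\sum a_n\tau^n$, which is the same for all small $\delta$. If
\begin{equation}\label{strip}
-\frac1{2b}<\Re(\alpha_j)<\frac b2\quad\text{for } j=1,2,3,
\end{equation}
then this series is Borel summable at $\tau=b^2$, and
\[
\Pi\cdot\frac1{b^2}\int_0^\infty e^{-t/b^2}B(t)\,dt=\ct.
\]
For arbitrary $\alpha$, the Borel sum exists for small $\tau>0$ and continues meromorphically along $(0,1)$. Its value at $b^2$, multiplied by $\Pi$, is $\ct$ whenever the denominator in \eqref{dozz} is nonzero.
\end{thm}

This is proved in Section \ref{borelsec}. In particular, the resummed path integral does not depend on the background. The region \eqref{strip} is open in $\C^3$. It contains all parameters for which \eqref{coulomb} is defined with $k=3$, and all charges of the form $\alpha_j\in Q/2+i\R$, which are the ones of most physical interest \cite{c26}. The last assertion covers the whole parameter space.

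The Borel transform of the spacelike DOZZ formula was analyzed by Benjamin, Collier, Maloney and Meruliya \cite{bcmm}, and Section \ref{borelsec} is close to their work in spirit. They start from the closed formula. The main point here is that the series comes from the path integral, which is a consequence of Theorem \ref{weak}.

One may hope that the error in Theorem \ref{weak} is zero, so that no resummation is needed. The last theorem, proved in Section \ref{sharpsec}, shows that this is false.

\begin{thm}[Optimality of the error]\label{sharp}
Let $k=3$ and $\beta>0$. Consider the charges $\alpha=(\talpha_1+u,\talpha_2-u,\talpha_3)/b$ with $u\in\C$, for all of which $w=1+\beta/b^2$. For each sufficiently small $\eta>0$, there is a constant $C$ such that for all small $b$,
\[
\sup_{|u|\le\eta}\biggl|\frac{\cc}{\ct}-1\biggr|\ge|\sin\pi w|\,e^{-C/b^2}.
\]
\end{thm}

These results have the following limitations. The exact identity concerns the Borel sum; we do not construct a cycle on which the integral itself equals $\ct$. We do not address Borel summability for $k\ge4$. Lastly, our order of integration is opposite to that of \cite{ugrs, cu}, and we neither use nor prove the conjectures of those papers.

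The idea behind Theorem \ref{weak} is to move the background along a complex line. After discarding an event of exponentially small probability, $\cf$ is holomorphic along this line. Because the contour follows the classical solution, the size of this function is subexponential in $1/b^2$, up to an arbitrarily small rate. By the theorem of \cite{c25}, it nearly agrees with $\ct/\Pi$ at order $1/b^2$ charge neutral points of the line. Each such point then reduces the difference everywhere else by a constant factor.

\section{Construction of the correlation functions}\label{constrsec}
In this section we construct the random variable $M$, obtain the bounds on it that are needed later, and prove Theorem \ref{kpoint}.

\subsection{Imaginary chaos}\label{chaossec}
Fix $p\in(1,\frac43]$ such that $\rho\in L^p$, and fix positive numbers $b_1$ and $\nu$ with $4b_1^2<\nu<4(1-1/p)$. Put $\vartheta:=\nu/2-2b_1^2$, and assume that $b\le b_1$. Constants $C$ may depend on these choices, but not on $b$.

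It is shown in \cite[Subsection 3.2]{c25} that
\[
G_\lambda(x,y)=\sum_{l\ge1}\lambda^l\frac{2l+1}{2l(l+1)}P_l(x\cdot y),
\]
where $P_l$ are the Legendre polynomials, that $G_\lambda\to G$ off the diagonal as $\lambda\uparrow1$, and that
\begin{equation}\label{gbounds}
-\tfrac98\le G_\lambda\le\lambda^{-1}(G+\tfrac{13}8)\quad\text{for }\tfrac12<\lambda<1.
\end{equation}
In particular, $\|G_\lambda u\|_\infty\le C\|u\|_p$ for all $\lambda$.

\begin{lmm}\label{kernel}
For $0\le\lambda<1$ and $u\in L^p$, we have $K_\lambda(y,y)\le C-\ln(1-\lambda)$ and
\[
\iint|u(x)u(y)\,\partial_\lambda K_\lambda(x,y)|\,da(x)da(y)\le C(1-\lambda)^{\nu-1}\|u\|_p^2.
\]
\end{lmm}
\begin{proof}
The first bound holds because $G_\lambda(y,y)\le\sum_l\lambda^l/l$. For the second, the generating function $\sum_{l\geq0} t^lP_l(x\cdot y)=\|x-ty\|^{-1}$ gives
\[
\partial_\lambda G_\lambda(x,y)=\frac1\lambda\biggl(\frac1{\|x-\lambda y\|}-1\biggr)-\frac1{2\lambda^2}\int_0^\lambda\biggl(\frac1{\|x-ty\|}-1\biggr)dt.
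\]
We have $3\|x-ty\|\ge1-t+\|x-y\|$. For $\lambda\le\frac12$, the series shows directly that $|\partial_\lambda G_\lambda|\le2$. Since $\nu<1$, it follows that
\[
|\partial_\lambda G_\lambda(x,y)|\le\frac C{1-\lambda+\|x-y\|}\le C(1-\lambda)^{\nu-1}\|x-y\|^{-\nu}.
\]
By Young's inequality, the kernel $\|x-y\|^{-\nu}$ defines a bounded bilinear form on $L^p\times L^p$, because $\nu<4(1-1/p)$. Apply this to the pairs $(|u|,|u|)$, $(|u|,\rho)$ and $(\rho,\rho)$.
\end{proof}

For complex-valued $u\in L^p$ and $0\le\lambda<1$, define
\[
M_\lambda(u):=\int u(y)e^{2ibW_\lambda(y)+2b^2K_\lambda(y,y)}da(y).
\]
Note that $M_0(u)=\int u$. The next lemma uses the fact that the bracket of an imaginary chaos martingale has a deterministic bound, an observation exploited in \cite{lrv23}.

\begin{lmm}\label{chaos}
As $\lambda\uparrow1$, $M_\lambda(u)$ converges in every $L^q$, $q<\infty$, to a random variable $M_1(u)$ with mean $\int u$. For $q\ge2$ and $0\le\lambda<1$,
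\begin{equation}\label{subgauss}
\|M_1(u)-M_\lambda(u)\|_{L^q}\le Cb\sqrt q\,(1-\lambda)^\vartheta\|u\|_p.
\end{equation}
Moreover, as $b\to0$, uniformly in $u$ and in $2\le q\le4/b^2$,
\begin{equation}\label{highmoment}
\|M_1(u)\|_{L^q}\le\|u\|_1+o(1)\|u\|_p.
\end{equation}
\end{lmm}
\begin{proof}
The field $W_\lambda$ has independent increments in $\lambda$. By It\^o's formula, $M_\lambda(u)$ is a continuous martingale. Since $|e^{2ibW_\lambda}|=1$, Lemma \ref{kernel} shows that the brackets of its real and imaginary parts grow at rate at most
\[
Cb^2(1-\lambda)^{-4b^2}(1-\lambda)^{\nu-1}\|u\|_p^2.
\]
Their increments over $[\lambda,1)$ are therefore at most $Cb^2(1-\lambda)^{2\vartheta}\|u\|_p^2$. A continuous martingale that starts at $0$ and has bracket at most $\sigma^2$ has $L^q$ norm at most $C\sigma\sqrt q$. This proves the convergence and \eqref{subgauss}.

Next, $|M_\lambda(u)|\le e^{Cb^2}(1-\lambda)^{-2b^2}\|u\|_1$. Combining this with \eqref{subgauss} at $\lambda=1-b$ gives \eqref{highmoment}.
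\end{proof}

Take $0<\lambda\le1$. The conditional expectation of $M_\lambda(u)$ given $(B_{lm})_{l\le L}$ is the integral below, so martingale convergence gives
\begin{equation}\label{modes}
M_\lambda(u)=\lim_{L\to\infty}\int u(y)e^{2ibW_{\lambda,L}(y)+2b^2K_{\lambda,L}(y,y)}da(y)
\end{equation}
almost surely and in every $L^q$. Thus $M_\lambda(u)$ is a function of the independent Gaussian variables $B_{lm}(\lambda^l)$, which we call the coordinates. Let $\psi$ be a real polynomial on $S^2$. By \eqref{modes}, translating finitely many coordinates by constant multiples of $1/b$ effects the change
\begin{equation}\label{shift}
M_\lambda(u)\longmapsto M_\lambda(ue^{i(\psi-(\rho,\psi))}).
\end{equation}

\begin{lmm}\label{nullset}
If $0<\lambda\le1$ and $u\ne0$ in $L^p$, then $\P(M_\lambda(u)\in\R)=0$.
\end{lmm}
\begin{proof}
Let $\xi$ be one of the coordinates, normalized to have variance $1$, and let $\xi\phi$ be its contribution to $W_\lambda$. Let $\E'$ denote conditional expectation given the other coordinates. By \eqref{modes},
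\[
M_\lambda(u)=\sum_{n\ge0}\frac{(2ib\xi)^n}{n!}\E'\bigl[M_\lambda(ue^{2b^2\phi^2}\phi^n)\bigr].
\]
The $n$th conditional expectation has $L^2$ norm at most $C^{n+1}$, where $C$ now depends on $u$ and $\phi$. So, given the other coordinates, $M_\lambda(u)$ is almost surely an entire function of $\xi$. Hence the conditional probability of $\{M_\lambda(u)\in\R\}$ is $0$ or $1$. This holds for each coordinate, so the event agrees almost surely with a tail event, and its probability is $0$ or $1$.

Suppose that the probability is $1$. Applying \eqref{shift} and taking expectations, we see that $\int ue^{i(\psi-(\rho,\psi))}$ is real for every real polynomial $\psi$. By approximation, this holds for every bounded measurable real $\psi$. Choose a set $S$ such that $\int_Su\ne0$ and $d:=\int_S\rho\in(0,\frac12)$, and take $\psi=t1_S$. Then
\[
e^{i(1-d)t}\int_Su+e^{-idt}\int_{S^c}u
\]
is real for all real $t$. This is impossible, since the four frequencies $\pm d$, $\pm(1-d)$ are distinct.
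\end{proof}

\subsection{Removing the cutoffs}
We can now prove the first main result.

\begin{proof}[Proof of Theorem \ref{kpoint}]
By the hypotheses, we can choose $p\in(1,\frac43]$ such that $1/p$ is less than $1-b^2$ and greater than all of the numbers $-2\talpha_j$ and $-2b\Re(\alpha_j)$. Then $\rho,f\in L^p$, and Subsection \ref{chaossec} applies with $b_1=b$.

As $L\to\infty$, $M_{\lambda,L}\to M_\lambda(f_\lambda)$ boundedly. As $\lambda\uparrow1$, $f_\lambda\to f$ in $L^p$, by \eqref{gbounds} and dominated convergence. By Lemma \ref{chaos}, $M_\lambda(f_\lambda)$ converges to $M:=M_1(f)$ in every $L^q$. If $\Re(w)\ge0$, the function $z^w$ has polynomial growth and is continuous off $\R$. So Lemma \ref{nullset} lets us take both limits inside the expectation. The prefactor $\Pi_{\lambda,L}$ tends to $\Pi$, and the formula for $\cc$ follows.

Next, let $n$ be a positive integer. Computing $\E(M_\lambda(f)^n)$ and letting $\lambda\uparrow1$, which is justified because $K_\lambda\ge-C$, we get
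\begin{equation}\label{moments}
\E(M^n)=\int_{(S^2)^n}\exp\biggl(-4b^2\sum_{l<l'}K(y_l,y_{l'})\biggr)\prod_{l=1}^nf(y_l)\,da(y_l).
\end{equation}
Now
\[
\sum_{l<l'}K(y_l,y_{l'})=\sum_{l<l'}G(y_l,y_{l'})-(n-1)\sum_lG\rho(y_l)+\binom n2R.
\]
If $w=n$, all terms involving $\rho$, $R$ and $\ell$ cancel in $\Pi\,\E(M^n)$, which leaves \eqref{coulomb}.

Finally, let $\alpha$ be real. View $\varphi$ as a map of $S^2$, with Jacobian $J$ with respect to $a$. Let stars denote the objects attached to the points $\varphi(x_j)$. We have
\[
G(\varphi(x),\varphi(y))=G(x,y)-\tfrac14\ln J(x)-\tfrac14\ln J(y),
\]
and uniqueness of the metric gives $J\cdot(\rho^*\circ\varphi)=\rho$. Therefore $K^*(\varphi(x),\varphi(y))=K(x,y)$ and $R^*=R-\frac12(\rho,\ln J)$. Since $b\sum_j\alpha_j+b^2(w-1)=-1$, we also get $J\cdot(f^*\circ\varphi)=e^\varrho f$, where
\[
\varrho:=\ell-\ell^*+b\sum_j\alpha_j\ln J(x_j)+b^2(w-1)(\rho,\ln J)\in\R.
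\]
Let $W$ be the limit of $W_{1,L}$, a Gaussian distribution with covariance $K$. By \eqref{modes}, $M$ is a square-integrable function of $W$ that satisfies
\[
\E\bigl[Me^{(W,u)-\frac12(u,Ku)}\bigr]=\int fe^{2ibKu}
\]
for all bounded real $u$. These relations determine $M$, because the exponentials span a dense subspace of $L^2$. Coupling the fields by $W^*\circ\varphi=W$, we conclude that $M^*=e^\varrho M$. So $\cc$ gets multiplied by
\[
e^{w\varrho}\,\frac{\Pi^*}{\Pi}=\prod_j\biggl(\frac{J(x_j)g(z_j)}{g(\varphi(z_j))}\biggr)^{\Delta_j}=\prod_j|\varphi'(z_j)|^{2\Delta_j}.
\]
In the first equality we used that $\alpha_j(bw+\sum_{j'\ne j}\alpha_{j'})=\Delta_j$.
\end{proof}

\section{The timelike DOZZ formula at weak coupling}\label{weaksec}
From now on, $k=3$ and $\tau:=b^2$. Unless stated otherwise, $C$ and $c$ are positive constants that depend only on the background and the points $x_j$.

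\subsection{An integral representation}
Put
\[
\theta_0:=\tau,\qquad\theta_j:=1+2b\alpha_j\quad(j=1,2,3),\qquad v:=\tau w=\tau+\tfrac12(1-\theta_1-\theta_2-\theta_3).
\]
Write $\theta=(\theta_1,\theta_2,\theta_3)$, and define
\begin{equation}\label{zdef}
\cz(\tau,\theta):=\biggl(\frac{\pi\Gamma(1-\tau)}{\Gamma(1+\tau)}\biggr)^w\tau^v\,\Gamma(w+1)\prod_{j=0}^3\frac{\Upsilon_b((\theta_j+v)/b)}{\Upsilon_b(\theta_j/b)}.
\end{equation}
The poles of $\Gamma(w+1)$ are cancelled by zeros of $\Upsilon_b(bw+b)$. Since $-\tau\gamma(-\tau)=\Gamma(1-\tau)/\Gamma(1+\tau)$, a comparison of \eqref{dozz} and \eqref{objects} shows that
\begin{equation}\label{fdef}
\ct=\Pi F,\qquad F:=\cz(\tau,\theta)\,e^{\mathcal P(\tau,\theta,R,\ell)/\tau},
\end{equation}
where $\mathcal P$ is a polynomial with real coefficients that depend only on the points $x_j$. Indeed, $\tau\Delta_j$, $\tau\alpha_j\alpha_{j'}$, $\tau b\alpha_j$ and $\tau w$ are all real polynomials in $(\tau,\theta)$. Our task is to compare $\cf$ with $F$.

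Define
\[
\omega(t):=\frac1{1-e^{-t}}-\frac1t
\]
and
\[
H(t):=\frac{1-e^{-vt}}{t(1-e^{-t})}\biggl(e^{-(1+\tau)t}-e^{-(1-v)t}+\sum_{j=1}^3\bigl(e^{-\theta_jt}-e^{-(1+\tau-\theta_j-v)t}\bigr)\biggr).
\]

\begin{lmm}\label{rep}
The set of points $(0,\theta)$ with $\theta_j=1+2\talpha_j$ for some background $\talpha$ has a neighborhood in $\C^4$ on which the following hold.
\begin{enumerate}
\item[(a)] Locally uniformly in $(\tau,\theta)$, we have $|H(t)|\le Ce^{-c|t|}$ for $|\arg t|\le\pi/4$.
\item[(b)] There is a holomorphic function $\Psi(\tau,\theta)$, real for real arguments, such that for real $\tau>0$,
\[
\cz(\tau,\theta)=\exp\biggl(\frac{\Psi(\tau,\theta)}\tau+\int_0^\infty\omega(\tau t)H(t)\,dt\biggr).
\]
\end{enumerate}
\end{lmm}
\begin{proof}
When multiplied out, $t(1-e^{-t})H(t)$ is a signed sum of terms $e^{-xt}$, where $x$ is one of
\begin{equation}\label{rates}
1,\quad1+\tau,\quad1-v,\quad1+\tau+v,\quad\theta_j,\quad\theta_j+v,\quad1+\tau-\theta_j,\quad1+\tau-\theta_j-v
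\end{equation}
with $1\le j\le3$. At $\tau=0$ and a background, we have $v=\beta\in(-1,\frac12)$, $\theta_j\in(0,1)$ and $\theta_j+\beta>0$. Also, $1-\theta_1-\beta=\theta_2+\theta_3+\beta>0$, and similarly for the other indices. So all numbers in \eqref{rates} are positive. Since $H$ is regular at $t=0$, this proves (a).

For (b), fix a real $\tau\in(0,1)$. Consider the convex set of $\theta\in\C^3$ for which all numbers in \eqref{rates} have positive real part. By analytic continuation, it suffices to treat the part of this set where $\Re(w)>-1$. There, \eqref{upsilon} applies to every factor in \eqref{zdef}. Let $d(x):=\frac12(1+\tau)-x$. Replacing $t$ by $bt$ in \eqref{upsilon} and using Frullani's integral, we get
\begin{align*}
\ln\Upsilon_b(x/b)&=-\frac{d(x)^2}{2\tau}\ln\tau\\
&\quad+\int_0^\infty\biggl(\frac{d(x)^2}\tau e^{-t}-\frac{e^{-xt}+e^{-(1+\tau-x)t}-2e^{-(1+\tau)t/2}}{(1-e^{-t})(1-e^{-\tau t})}\biggr)\frac{dt}t.
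\end{align*}
In the same way, Malmst\'en's formula gives
\[
\ln\Gamma(w+1)=-w\ln\tau+\int_0^\infty\biggl(we^{-t}-\frac{e^{-\tau t}(1-e^{-vt})}{1-e^{-\tau t}}\biggr)\frac{dt}t.
\]
The definition of $v$ implies that $\sum_{j=0}^3(d(\theta_j+v)^2-d(\theta_j)^2)=-2v(1-\tau)$. Hence the multiples of $\ln\tau$ cancel in $\ln\cz$, and adding up the integrals gives
\[
\ln\cz=w\ln\frac{\pi\Gamma(1-\tau)}{\Gamma(1+\tau)}+\int_0^\infty\biggl(\frac{w(2\tau-1)e^{-t}}t+\frac{H(t)}{1-e^{-\tau t}}\biggr)dt.
\]
Since $1/(1-e^{-\tau t})=1/(\tau t)+\omega(\tau t)$, this is the claim, with
\[
\Psi(\tau,\theta):=v\ln\frac{\pi\Gamma(1-\tau)}{\Gamma(1+\tau)}+\int_0^\infty\bigl(v(2\tau-1)e^{-t}+H(t)\bigr)\frac{dt}t.
\]
This function is holomorphic, by (a) and the identity $H(0)=v(1-2\tau)$.
\end{proof}

\subsection{Complex backgrounds}
For a background with density $\rho$, let
\[
\Lambda:=\sup\biggl\{\int\rho\,(u-(\rho,u))^2:\ u\in H^1(S^2;\R),\ \int|\nabla u|^2\le2\pi\biggr\}.
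\]
Then $2\pi/\Lambda$ is the first nonzero eigenvalue of the Friedrichs Laplacian of the corresponding cone metric. We need the Lichnerowicz--Obata bound for such metrics \cite{luotian, mw}: if the curvature is a positive constant, and there are at least three cone points, all with angles less than $2\pi$, then this eigenvalue is strictly larger than twice the curvature. Since our curvature is $-4\pi\beta$, every background satisfies
\begin{equation}\label{gap}
1+4\beta\Lambda>0.
\end{equation}

Now fix the background $\talpha$ of Theorem \ref{weak}. Choose a real affine line $s\mapsto\talpha(s)$ and a compact interval $I$, containing $0$ and $\beta$ in its interior, such that
\[
\talpha(\beta)=\talpha,\qquad-1-\sum_j\talpha_j(s)=s,
\]
and $\talpha(s)$ is a background for each $s\in I$. This is possible because the set of backgrounds is open and convex, and contains $(-\frac13,-\frac13,-\frac13)$. Let $\rho_s$, $\ell_s$ and $\Lambda_s$ be the quantities attached to $\talpha(s)$. Fix $p\in(1,\frac43]$ with $1/p>-2\talpha_j(s)$ for all $j$ and all $s\in I$.

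\begin{lmm}\label{ift}
The map $s\mapsto(\rho_s,\ell_s)\in L^p\times\C$ extends holomorphically to a complex neighborhood of $I$. The extension satisfies $\int\rho_s=1$ and equation \eqref{meanfield}, with $(\talpha(s),s)$ in place of $(\talpha,\beta)$.
\end{lmm}
\begin{proof}
For $\phi\in C(S^2)$, let $\mathcal R(s,\phi)$ be the function $\exp(-4\sum_j\talpha_j(s)G(x_j,\cdot)-4s\phi)$ divided by its integral. For $t\in I$, this is a holomorphic $L^p$-valued map near $(t,G\rho_t)$. We solve the equation $\phi-G\mathcal R(s,\phi)=0$. Its linearization in $\phi$ at $(t,G\rho_t)$ is
\[
u\longmapsto u+4tG\bigl(\rho_t(u-(\rho_t,u))\bigr),
\]
which is a real operator, and a compact perturbation of the identity. A real function $u$ in its kernel satisfies
\[
\frac1{2\pi}\int|\nabla u|^2=-4t\int\rho_t(u-(\rho_t,u))^2.
\]
By \eqref{gap}, $u$ is constant, and hence zero. So the linearization is invertible, and the implicit function theorem gives a holomorphic solution near each $t\in I$. This solution is real for real $s$, where it must equal $G\rho_s$ by uniqueness in \eqref{meanfield}. The local solutions therefore fit together.
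\end{proof}

Let $\Omega$ be a thin open rectangle, symmetric about the real axis, that meets this axis in the interior of $I$. We take it so thin that all functions of $s$ below are holomorphic near $\overline\Omega$. Let $\eta>0$ be small, and take $\zeta\in\C^3$ with $\max_j|\zeta_j|\le\eta$. The phrase `for small $\tau$' will mean that $\tau$ is below a threshold that depends on $\eta$ and $\delta$, but not on $\zeta$ or $s$.

For $s\in\Omega$, consider the charges
\[
\alpha=\frac{\talpha(s)+\zeta}b,\qquad\text{for which}\qquad w=1+\frac{s-\zeta_1-\zeta_2-\zeta_3}\tau.
\]
Define $K_s$, $f_s$, $\Pi_s$ and $F_s$ by \eqref{objects} and \eqref{fdef}, using these charges and $(\rho_s,\ell_s)$. By Lemma \ref{ift},
\begin{equation}\label{fs}
f_s=\rho_s\exp\biggl(-4\sum_j\zeta_j(G(x_j,\cdot)-G\rho_s)\biggr),\qquad\text{so}\qquad\|f_s-\rho_s\|_p\le C\eta.
\end{equation}

We also need the chaos for the complex background. The symbols $W_\lambda$, $K$ and $M_\lambda(\cdot)$ will continue to refer to the fixed background $\rho=\rho_\beta$. Note that
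\[
Z_\lambda-(\rho_s,Z_\lambda)=W_\lambda-\xi_{s,\lambda},\qquad\xi_{s,\lambda}:=(\rho_s,W_\lambda).
\]
By Lemma \ref{kernel}, the complex Gaussian variable $\xi_{s,\lambda}$ has a limit $\xi_s$ as $\lambda\uparrow1$, and for $q\geq 2$,
\begin{equation}\label{xibound}
\|\xi_s-\xi_{s,\lambda}\|_{L^q}\le C\sqrt q\,(1-\lambda)^\vartheta.
\end{equation}
Consequently, the following limit exists in every $L^q$:
\[
N_s:=\lim_{\lambda\uparrow1}\int f_s\,e^{2ib(W_\lambda-\xi_{s,\lambda})+2b^2\E(W_\lambda-\xi_{s,\lambda})^2}=e^{-2ib\xi_s}M_1(u_s).
\]
Here $u_s:=f_s\exp(2\tau(\rho_s,K\rho_s)-4\tau K\rho_s)$, so that $\|u_s-\rho_s\|_p\le C\eta$ for small $\tau$. For real $s$, $N_s$ is the random variable $M$ of Theorem \ref{kpoint} for the background $\talpha(s)$. In particular, $\xi_\beta=0$ and $N_\beta=M$.

The derivation of \eqref{moments}, and the cancellation that follows it, do not require $\rho_s$ to be real. Combining them with the charge neutral case of the timelike DOZZ formula, we get
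\begin{equation}\label{neutral}
\E(N_s^w)=F_s\quad\text{whenever $w$ is a positive integer.}
\end{equation}

\begin{lmm}\label{size}
We have
\[
F_s=\exp\biggl(\frac{\Phi(s,\tau,\zeta)}\tau+\int_0^\infty\omega(\tau t)H(t)\,dt\biggr),
\]
where $\Phi$ is holomorphic near $\overline\Omega\times\{0\}\times\{0\}$ and $\Phi(s,0,0)=0$ for all $s$. Consequently, $e^{-C\eta/\tau}\le|F_s|\le e^{C\eta/\tau}$ for small $\tau$.
\end{lmm}
\begin{proof}
The formula follows from \eqref{fdef} and Lemmas \ref{rep} and \ref{ift}, with $\Phi=\Psi+\mathcal P$. The integral is bounded, and $\Phi$ is real for real arguments.

Take a real $s>0$ in $\Omega$, and let $\zeta=0$ and $\tau=s/(n-1)$, so that $w=n$ and $f_s=\rho_s$. Since $K_s\rho_s=0$, Jensen's inequality in \eqref{moments} gives $\E(N_s^n)\ge1$. The bound \eqref{highmoment}, applied to the background $\talpha(s)$, gives $\E(N_s^n)\le e^{o(n)}$. By \eqref{neutral}, letting $n\to\infty$ shows that $\Phi(s,0,0)=0$. This extends to all $s$ by analyticity, and the last claim follows.
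\end{proof}

\subsection{Bounds on the path integral}
The maps $s\mapsto\xi_s$ and $s\mapsto M_1(u_s)$ are holomorphic near $\overline\Omega$ with values in each $L^q$. By Cauchy's formula, they have versions that are almost surely holomorphic in $s$, and we use these versions. For $0<\delta\le\frac12$, define the events
\[
\cg_s:=\{|N_s-1|\le\delta,\ b|\xi_s|\le\delta\},\qquad\cg:=\bigcap_{s\in\Omega}\cg_s.
\]

\begin{lmm}\label{good}
There is $c_0>0$, depending on $\delta$ but not on $\eta$, such that $\P(\cg^c)\le e^{-c_0/\tau}$ for all sufficiently small $\eta$ and small $\tau$. Moreover, $\|N_s\|_{L^q}\le C$ for $s\in\Omega$ and $q\le2/\tau$.
\end{lmm}
\begin{proof}
Let $S:=\sup_{s\in\Omega}(|M_1(u_s)-1|+b|\xi_s|)$. By \eqref{subgauss} and \eqref{xibound} with $\lambda=0$, and Cauchy's formula on a contour around $\overline\Omega$,
\[
\|S\|_{L^q}\le C(b\sqrt q+\eta).
\]
Take $q=c\delta^2/\tau$ and $\eta\le c\delta$, with $c$ so small that the right side is at most $\delta/(4e)$. Then $\P(S>\delta/4)\le e^{-q}$ by Markov's inequality. Since $S\le\delta/4$ implies $\cg$, the first claim follows. The second follows from \eqref{subgauss}, the bound $\|e^{-2ib\xi_s}\|_{L^{2q}}\le e^{Cq\tau}$, and the Cauchy--Schwarz inequality.
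\end{proof}

The next lemma is the key estimate. It is where we use the fact that the contour passes through a nondegenerate critical point.

\begin{lmm}\label{laplace}
If $\Omega$ is thin enough and $\delta$ is small enough, there is $r\in(1,2)$ such that for all sufficiently small $\eta$, small $\tau$, and $s\in\Omega$,
\[
\E(|N_s^w|^r;\,\cg_s)\le e^{C\eta/\tau}.
\]
\end{lmm}
\begin{proof}
Assume that $\eta\le\delta$. We first remove the small scales. Let $\mathcal B$ be the event that $|M_1(u_s)-M_\lambda(u_s)|>\eta$ or $b|\xi_s-\xi_{s,\lambda}|>\eta$. By \eqref{subgauss} and \eqref{xibound} with $q=1/\tau$,
\[
\P(\mathcal B)\le2\bigl(C(1-\lambda)^\vartheta/\eta\bigr)^{1/\tau}.
\]
On $\cg_s$ we have $|N_s^w|^r\le e^{C/\tau}$. So we can fix $\lambda<1$, depending on $\eta$ but not on $\tau$, such that $\mathcal B$ contributes at most $2$ to the expectation.

We now work on $\cg_s\setminus\mathcal B$. Let
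\[
U_s:=2b(Z_\lambda-(\rho_s,Z_\lambda)),\qquad D_s:=\int\rho_s(e^{iU_s}-1-iU_s).
\]
Then $|\Im(U_s)|\le2b|\xi_{s,\lambda}|\le4\delta$ and $\int\rho_sU_s=0$. Since $K_\lambda$ is bounded and $\|u_s-\rho_s\|_1\le C\eta$, we get that for small $\tau$,
\[
|N_s-1-D_s|\le C\eta.
\]
Also, $|\tau w-s|\le C\eta$, and $|\Log z-(z-1)|\le\delta|z-1|$ whenever $|z-1|\le\delta$. Therefore,
\begin{equation}\label{logbound}
\tau\ln|N_s^w|\le\Re(sD_s)+C\delta|D_s|+C\eta.
\end{equation}

Let $t:=\Re(s)$ and $p':=p/(p-1)$. On the strip $|\Im(z)|\le2$, the function $e^{iz}-1-iz$ is bounded by $C|z|^2$, and its derivative by $C|z|$. Moreover, $\|\rho_s-\rho_t\|_p\le C|\Im(s)|$, and $U_s-U_t$ is the constant $2b(\rho_t-\rho_s,Z_\lambda)$. So H\"older's inequality gives
\[
|D_s|\le C\tau\|Z_\lambda\|_{2p'}^2,\qquad|D_s-D_t|\le C\tau|\Im(s)|\,\|Z_\lambda\|_{2p'}^2.
\]
Since $U_t$ is real and $\rho_t\ge0$, we have $-\frac12\int\rho_tU_t^2\le\Re(D_t)\le0$. Thus \eqref{logbound} yields
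\[
\ln|N_s^w|\le\mathcal N(Z_\lambda)^2+C\eta/\tau,
\]
where $\mathcal N$ is the seminorm defined by
\[
\mathcal N(u)^2:=2\max\{-t,0\}\int\rho_t(u-(\rho_t,u))^2+C(\delta+|\Im(s)|)\|u\|_{2p'}^2.
\]
The constant in this definition does not depend on $\lambda$, $\eta$ or $\delta$.

Let $\mathcal H$ be the set of real $u$ with $\int u=0$ and $\int|\nabla u|^2\le2\pi$. By the Sobolev inequality, $\mathcal H$ is bounded in $L^{2p'}$. This implies that $\Lambda_t$ is continuous in $t\in I$, and that on $\mathcal H$,
\[
\mathcal N(u)^2\le2\max\{-t,0\}\Lambda_t+C(\delta+|\Im(s)|).
\]
By \eqref{gap}, if $\Omega$ is thin and $\delta$ is small, the right side is at most a constant $\sigma^2<\frac12$. Choose $r\in(1,2)$ with $2r\sigma^2<1$. The Cameron--Martin unit ball of $Z_\lambda$ is contained in $\mathcal H$, so Gaussian concentration gives
\[
\P(\mathcal N(Z_\lambda)>\E\mathcal N(Z_\lambda)+x)\le e^{-x^2/2\sigma^2}\quad\text{for }x>0.
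\]
Hence $\E\exp(r\mathcal N(Z_\lambda)^2)$ is bounded by a constant that depends on $\lambda$, but not on $s$ or $\tau$. For small $\tau$, this constant is at most $e^{\eta/\tau}$, which proves the lemma.
\end{proof}

\subsection{Interpolation from the charge neutral points}
We now have all the ingredients for the second main result.

\begin{proof}[Proof of Theorem \ref{weak}]
Fix $\Omega$, $\delta$ and $r$ as in Lemma \ref{laplace}, and then $c_0$ as in Lemma \ref{good}. Given the charges in the theorem, let $\zeta:=b\alpha-\talpha$, so that they correspond to $s=\beta$. The function
\[
E(s):=\E(N_s^w;\,\cg)-F_s
\]
is holomorphic on $\Omega$, because $\cg$ does not depend on $s$ and $|N_s-1|\le\frac12$ on $\cg$. By Lemmas \ref{size} and \ref{laplace}, $|E|\le e^{C\eta/\tau}$ on $\Omega$.

Let $m:=\lfloor\epsilon/\tau\rfloor$, where $\epsilon\in(0,1)$ is chosen below, and consider the points
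\[
s_n:=\zeta_1+\zeta_2+\zeta_3+(n-1)\tau,\qquad n=1,\ldots,m.
\]
If $\epsilon$ and $\eta$ are small, they lie in a fixed closed disk in $\Omega$ centered at $0$. At $s_n$ we have $w=n$. By \eqref{neutral}, Lemma \ref{good} and the Cauchy--Schwarz inequality,
\[
|E(s_n)|=|\E(N_{s_n}^n;\,\cg^c)|\le C^me^{-c_0/2\tau}.
\]
Let $\mathcal L$ be the polynomial of degree less than $m$ that agrees with $E$ at $s_1,\ldots,s_m$. By Lagrange's formula, on $\Omega$ we have
\[
|\mathcal L|\le C^me^{-c_0/2\tau}\sum_{n=1}^m\frac{(C/\tau)^{m-1}}{(n-1)!\,(m-n)!}\le(C/\epsilon)^{\epsilon/\tau}e^{-c_0/2\tau}.
\]
Fix $\epsilon$, independently of $\eta$, so small that the right side is at most $e^{-c_0/4\tau}$.

Map $\Omega$ conformally onto the unit disk, sending $\beta$ to $0$. The images of the points $s_n$ have modulus at most $e^{-c_1}$, where $c_1>0$ depends only on $\Omega$ and $\beta$. Since $E-\mathcal L$ vanishes at these $m$ points, dividing it by the corresponding Blaschke product and using the maximum principle gives
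\begin{equation}\label{ebeta}
|E(\beta)|\le|\mathcal L(\beta)|+e^{-c_1m}\sup_\Omega|E-\mathcal L|\le2e^{-c_0/4\tau}+e^{-c_1m+C\eta/\tau}.
\end{equation}

It remains to remove the event $\cg$ at $s=\beta$. Suppose that $\Re(w)<0$. Since $\xi_\beta=0$, we have $\cf=\E(M^w;\cg_\beta)$. H\"older's inequality and Lemmas \ref{good} and \ref{laplace} then give
\begin{equation}\label{tail}
|\cf-\E(M^w;\,\cg)|\le e^{C\eta/\tau}e^{-(1-1/r)c_0/\tau}.
\end{equation}
Suppose instead that $\Re(w)\ge0$. Then $\Re(w)\le1/\tau$ and $|\Im(w)|\le3\eta/\tau$. By \eqref{highmoment} and \eqref{fs}, $\|M\|_{L^{2/\tau}}\le1+C\eta$ for small $\tau$. So $\E|M^w|^2\le e^{C\eta/\tau}$, and \eqref{tail} holds in this case as well.

Combine \eqref{ebeta}, \eqref{tail} and the lower bound on $|F_\beta|$ from Lemma \ref{size}. The numbers $c_0$, $c_1$, $\epsilon$, $r$ and $C$ do not depend on $\eta$. So, if $\eta$ is small enough, there is $c>0$, depending also on $\delta$, such that for small $\tau$,
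\begin{equation}\label{mainest}
|\cf-F|\le e^{-c/\tau}|F|.
\end{equation}
Multiplying by $|\Pi|$ gives the theorem.
\end{proof}

\section{Borel summation of the loop expansion}\label{borelsec}
Fix $\talpha$ and $\kappa$, and let $\theta_j(\tau):=1+2\talpha_j+2\tau\kappa_j$. Let $F(\tau)$ be the function \eqref{fdef} at $\theta=\theta(\tau)$, with $\sqrt\tau$ in place of $b$. By \eqref{zdef}, it is meromorphic on $\{|\tau|<1,\ \Re(\tau)>0\}$. In this section, $\tau$ is a free variable and constants may depend on $\kappa$.

\subsection{Gevrey bounds}
We will use the Nevanlinna--Sokal theorem \cite{sokal}. Suppose that $u$ is holomorphic on the disk $\mathbb D_T:=\{\tau:\Re(1/\tau)>1/T\}$, and that there are numbers $u_m$, $C$ and $A$ such that
\begin{equation}\label{gevrey}
\biggl|u(\tau)-\sum_{m<n}u_m\tau^m\biggr|\le CA^nn!\,|\tau|^n\quad\text{for all }n\ge0
\end{equation}
on this disk. Then $\sum u_m\tau^m$ is Borel summable at each $\tau\in(0,T)$, with sum $u(\tau)$.

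\begin{lmm}\label{gevlmm}
For some $r_0>0$, the function $F$ satisfies a bound of the form \eqref{gevrey} on the half-disk $\{|\tau|<r_0,\ \Re(\tau)>0\}$.
\end{lmm}
\begin{proof}
Write $H(t,\tau)$ for $H(t)$ at $(\tau,\theta(\tau))$. By Lemma \ref{size} and analytic continuation from real $\tau$, on a small half-disk we have $F=e^{u+u'}$, where
\[
u(\tau):=\int_0^\infty\omega(\tau t)H(t,\tau)\,dt,\qquad u'(\tau):=\frac{\Phi(\beta,\tau,\tau\kappa)}\tau.
\]
Since $\Phi(\beta,0,0)=0$, the function $u'$ is holomorphic near $0$. So it satisfies \eqref{gevrey} if $r_0<1$ is small.

To treat $u$, we use an elementary fact. Suppose that $\phi$ is holomorphic and bounded by $1$ on the disk $|z|\le d$, and that $|\phi(\tau)|\le1$ at some point $\tau$, not necessarily in this disk. Then the Taylor polynomial of $\phi$ of degree $n-1$ differs from $\phi(\tau)$ by at most $3(2|\tau|/d)^n$. This follows from Cauchy's estimates, by summing the tail of the series if $|\tau|\le d/2$ and its first $n$ terms otherwise.

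The function $\omega$ is bounded on the unit disk, and on each sector $|\arg z|\le\pi/2-\epsilon$. By Lemma \ref{rep}(a), we may therefore rotate the ray of integration to $\arg t=-\frac12\arg\tau$. On the new ray, $|\arg t|$ and $|\arg(\tau t)|$ are at most $\pi/4$. For such $t$, the function $z\mapsto\omega(zt)H(t,z)$ is bounded by $Ce^{-c|t|}$, both on the disk $|z|\le r_0/(1+|t|)$ and at $z=\tau$. Its $n$th Taylor remainder at $\tau$ is thus at most
\[
Ce^{-c|t|}\bigl(2(1+|t|)|\tau|/r_0\bigr)^n.
\]
Its Taylor coefficients are holomorphic and exponentially decaying in the sector $|\arg t|\le\pi/4$, so their integrals do not depend on the ray. Integrating over $t$ proves \eqref{gevrey} for $u$.

Finally, fix $A$, and consider the Banach space of functions satisfying \eqref{gevrey} on the half-disk, normed by the best constant $C$. If $\mathrm r_n$ denotes the remainder in \eqref{gevrey}, then for $\phi,\phi'$ in this space,
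\[
\mathrm r_n(\phi\phi')=\mathrm r_n(\phi)\phi'+\sum_{m<n}\phi_m\tau^m\,\mathrm r_{n-m}(\phi').
\]
Since $\sum_{m\le n}m!(n-m)!\le3\,n!$, we get $\|\phi\phi'\|\le3\|\phi\|\|\phi'\|$. So the exponential series converges in this space, and $F=e^{u+u'}$ belongs to it when $A$ is large.
\end{proof}

\subsection{The exact formula}
\begin{proof}[Proof of Theorem \ref{exact}]
By Lemma \ref{gevlmm}, $F$ has an asymptotic expansion $\sum a_n\tau^n$. By \eqref{mainest} with $\zeta=\tau\kappa$, this is also the asymptotic expansion of $\cf(\tau)$, for every small $\delta$.

Call $T\in(0,1)$ admissible if $0<\Re(\theta_j(T))<1+T$ for $j=1,2,3$. Every small $T$ is admissible. Condition \eqref{strip} says that $b^2$ is admissible, and then so is some $T>b^2$.

Let $T$ be admissible, and take any nonzero $\tau\in\overline{\mathbb D_T}$. Since $0<\theta_j(0)<1$ and $\Re(1/\tau)\ge1/T$,
\[
\Re\biggl(\frac{\theta_j(\tau)}\tau\biggr)\ge\frac{\Re(\theta_j(T))}T>0,\qquad\Re\biggl(\frac{1+\tau-\theta_j(\tau)}\tau\biggr)\ge\frac{1+T-\Re(\theta_j(T))}T>0.
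\]
For $\theta_0=\tau$, the two ratios are $1$ and $1/\tau$, which also have positive real parts. A denominator in \eqref{zdef} can vanish only if one of these ratios equals $-m-n/\tau$ with $m,n\ge0$, so no denominator vanishes.

Thus $F$ is holomorphic near $\overline{\mathbb D_T}\setminus\{0\}$, and is bounded on the part of $\mathbb D_T$ where $|\tau|\ge r_0$. After increasing $A$ and $C$, the bound of Lemma \ref{gevlmm} therefore holds on all of $\mathbb D_T$. By the Nevanlinna--Sokal theorem, $\sum a_n\tau^n$ has Borel sum $F(\tau)$ for $0<\tau<T$. Since $F$ is meromorphic along $(0,1)$ and $\Pi F(b^2)=\ct$ by \eqref{fdef}, all claims follow.
\end{proof}

The proof gives another characterization of the Borel sum when $\beta>0$ and $\kappa=0$. As a function of $w=1+\beta/\tau$, $F$ is bounded and holomorphic in a right half-plane, and it equals the charge neutral path integral $\E(M^w)$ at the integers in this half-plane. By Carlson's theorem, it is the only function with these properties.

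\section{Optimality of the error}\label{sharpsec}
The timelike DOZZ formula is holomorphic in the charges. We prove Theorem \ref{sharp} by showing that $\E(M^w)$ violates the mean value property by at least an exponentially small amount.

\subsection{A defect in the mean value property}
Let $w\ge1$ be real. For a function $\phi$ that is holomorphic near the disk $\{|u|\le\eta\}$, let
\[
\mathcal D(\phi):=\frac1{2\pi}\int_0^{2\pi}\Re\bigl(\phi(\eta e^{ix})^w\bigr)dx-\Re\bigl(\phi(0)^w\bigr).
\]

\begin{lmm}\label{defect}
With solutions counted according to multiplicity,
\[
\mathcal D(\phi)=\frac{\sin\pi w}\pi\int_0^\infty wt^{w-1}\sum_{|u|<\eta,\ \phi(u)=-t}\ln\frac\eta{|u|}\,dt.
\]
\end{lmm}
\begin{proof}
The function $\Re(z^w)$ is continuous on $\C$ and harmonic off $(-\infty,0]$. At $z=-t+iy$ with $t>0$, it equals $t^w\cos\pi w+wt^{w-1}|y|\sin\pi w+O(y^2)$. So its Laplacian is the measure $2wt^{w-1}\sin(\pi w)\,dt$ on the negative axis. Hence, for each $T>0$,
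\[
\Re(z^w)-\frac{\sin\pi w}\pi\int_0^Twt^{w-1}\ln|z+t|\,dt
\]
is harmonic in $|z|<T$. Take $T>\max_{|u|\le\eta}|\phi(u)|$, substitute $z=\phi(u)$, and apply Jensen's formula to $\phi+t$.
\end{proof}

Thus the sign of $\mathcal D(\phi)$ does not depend on $\phi$, and there is no cancellation when $\phi$ is averaged.

\subsection{The lower bound}
\begin{proof}[Proof of Theorem \ref{sharp}]
In this proof, constants may depend on $\eta$. For the charges in the theorem, $f$ is equal to
\[
f^u:=\rho\,e^{-4u(G(x_1,\cdot)-G(x_2,\cdot))}.
\]
If $\eta$ is small, $u\mapsto f^u\in L^p$ is holomorphic for $|u|<3\eta$. So $\mathcal M(u):=M_1(f^u)$ has a version that is almost surely holomorphic there. Let $m(u):=\int f^u$. Then $m(0)=1$, and $m$ is not constant because $m''(0)>0$. Choose $\eta'\in(0,\eta)$ and $d>0$ such that $|1-m(u)|>3d$ on the circle $|u|=\eta'$. Define the event
\[
\mathcal E:=\Bigl\{\sup_{|u|\le\eta}|\mathcal M(u)+m(u)|\le2d\Bigr\}.
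\]

On $\mathcal E$, for each $t\in[1,1+d]$, the function $\mathcal M+t$ is within $3d$ of $1-m$. By Rouch\'e's theorem, it has a zero in $|u|<\eta'$. Since $w\ge1$, Lemma \ref{defect} gives
\begin{equation}\label{lower}
|\E\mathcal D(\mathcal M)|\ge\frac{|\sin\pi w|}\pi\,d\,\ln(\eta/\eta')\,\P(\mathcal E).
\end{equation}

We now bound $\P(\mathcal E)$ from below. Take a set $S$ with $\int_S\rho=\frac12$. The function $\psi_0:=2\pi1_S$ satisfies $e^{i(\psi_0-(\rho,\psi_0))}=-1$ everywhere. Approximating $\psi_0$ in $L^{p'}$, we find a real polynomial $\psi$, independent of $b$, such that
\[
\biggl|\int f^ue^{i(\psi-(\rho,\psi))}+m(u)\biggr|\le d\quad\text{for }|u|\le\eta.
\]
Let $\P'$ be the law of the coordinates after the translation \eqref{shift}. Under $\P'$, the function $\mathcal M$ is distributed as $u\mapsto M_1(f^ue^{i(\psi-(\rho,\psi))})$ is under $\P$. By \eqref{subgauss} and Cauchy's formula, the maximum distance of the latter from its mean, over $|u|\le\eta$, has expectation at most $Cb$. So $\P'(\mathcal E)\ge\frac12$ for small $b$. The translation has size $O(1/b)$, so the Cauchy--Schwarz inequality gives
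\[
\frac14\le\P(\mathcal E)\,\E\biggl[\biggl(\frac{d\P'}{d\P}\biggr)^2\biggr]\le\P(\mathcal E)\,e^{C/b^2}.
\]

By Fubini's theorem, $\E\mathcal D(\mathcal M)$ is the average of $\Re(\cf)$ over $|u|=\eta$ minus its value at $u=0$. By Lemma \ref{size}, $F$ is holomorphic in $u$, nonzero, and bounded by $e^{C/b^2}$. In particular, the corresponding difference for $\Re(F)$ vanishes. Therefore,
\[
|\E\mathcal D(\mathcal M)|\le2\sup_{|u|\le\eta}|\cf-F|\le2e^{C/b^2}\sup_{|u|\le\eta}\biggl|\frac{\cc}{\ct}-1\biggr|.
\]
Together with \eqref{lower} and the lower bound on $\P(\mathcal E)$, this proves the theorem.
\end{proof}

\end{document}
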